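# Local Minimum-Cost Flow in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that minimum-cost flow with positive costs can be solved exactly and deterministically in time almost linear in the volume of the support of its optimal dual solution, however large the graph is. The graph may be directed and capacitated, and the costs may be convex. We also obtain almost-linear local algorithms for exact maximum flow, ℓ_p-norm flow diffusion and ℓ₁-regularized PageRank. Finally, we detect a cut of size λ and volume ν near a seed deterministically in time (νλ)^{1+o(1)}, improving the randomized O(νλ²) bound. The main tool is a barrier-based oracle that halves the optimality gap while reading few new arcs.

## 1. Results

### 1.1 The problem

An *instance* is a directed multigraph with an integer balance $b_v$ at each vertex. Each arc has an integer capacity $u_e\ge1$ and a convex cost $c_e:[0,u_e]\to\mathbb R$ with $c_e(0)=0$. Between consecutive integers, $c_e$ is linear with a nonnegative integer slope.

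Vertices with $b_v>0$ are *sources*, and $\Delta\ge1$ is their total supply. Vertices with $b_v<0$ are *sinks*. Put $t_v=\max(-b_v,0)$. For a flow $0\le f\le u$, let
$$\mathrm{ex}_f(v)=b_v+\text{inflow}(v)-\text{outflow}(v).$$
The flow is *feasible* if $\mathrm{ex}_f\le0$. We minimize $c(f)=\sum_ec_e(f_e)$ over feasible flows.

A potential $x\ge0$ *certifies* a feasible flow $f$ if:

- **(C1)** $\mathrm{ex}_f(v)=0$ whenever $x_v>0$;
- **(C2)** for each arc $e=(v,w)$, the value $f_e$ minimizes $c_e(z)-(x_v-x_w)z$ on $[0,u_e]$.

By LP duality, $f$ is optimal exactly when it is certified. A potential that certifies one optimal flow certifies all of them, and we call it optimal. For fixed $f$, the conditions are difference constraints with integer bounds. Hence there is a least optimal potential $x^*$, and it is integral.

Put $d_v=1+\mathrm{outdeg}(v)$ and $\mathrm{vol}(S)=\sum_{v\in S}d_v$. Let $\mathrm{cap}(S)$ be the total capacity of the arcs leaving $S$.

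**Model.** The algorithm receives the list of sources and an integer $U\ge 2$ bounding $\Delta$, the arc capacities and the slopes. For a vertex it has seen, it may query the balance, the degree, any out-arc, and values of that arc's cost. Outputs are sparse vectors. We count queries and arithmetic operations.

*Almost linear in $k$* means time
$$k^{1+o(1)}+2^{O(\sqrt{\log U})}.$$
This is $k^{1+o(1)}$ when $U\le k^{O(1)}$, and it never depends on the size of the graph. The bound is unchanged if we replace $U$ by $(kU)^{O(1)}$, or multiply $k$ or the time by $\mathrm{polylog}(kU)$. We use this freely. All our algorithms are deterministic.

### 1.2 New results

**Theorem 1 (output-sensitive minimum-cost flow).** Suppose the instance is feasible and all slopes are positive. Let $\nu=\mathrm{vol}(\mathrm{supp}\,x^*)$. Without knowing $\nu$, one can compute $x^*$ and an integral optimal flow in time almost linear in $\nu$, reading $\nu\,\mathrm{polylog}(\nu U)$ arcs.

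Merely checking (C2) requires reading all arcs out of vertices in $\mathrm{supp}\,x^*$. For one unit of supply and non-binding capacities, this support is the ball explored by Dijkstra's algorithm. Theorem 1 extends that locality to general flows.

The next theorem allows zero costs. Call an instance *$k$-local* if its arcs are divided into *explicit* arcs, given in a list, and *hidden* arcs, such that:

- there are at most $k$ sources and explicit arcs in total;
- each $v$ has at most $h_v$ hidden out-arcs, where the integer $h_v$ can be queried and $t_v\ge h_v\Delta/k$.

This is the usual setting of local flow algorithms, in which sink capacity is proportional to degree.

**Theorem 2.** For a feasible $k$-local instance, an integral optimal flow and an integral optimal potential can be computed in time almost linear in $k$, reading $k\,\mathrm{polylog}(kU)$ arcs. Each source has excess exactly zero in this flow.

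**Corollary 3 (local maximum flow).** In any $k$-local instance, feasible or not, one can route the maximum possible amount of supply to the sinks in time almost linear in $k$. In the same time one finds a minimum cut, that is, a set maximizing $b(S)-\mathrm{cap}(S)$.

**Corollary 4 (local cuts).** Take a directed capacitated graph, a seed $s$, and positive integers $\nu,\lambda,1/\epsilon$ with $\lambda\le U$. In time almost linear in $\nu/\epsilon$, one can either

- find $S\ni s$ with $\mathrm{cap}(S)\le(1+\epsilon)\lambda$ and $\mathrm{vol}(S)\le2\nu/\epsilon$, or
- certify that no $L\ni s$ has $\mathrm{cap}(L)\le\lambda$ and $\mathrm{vol}(L)\le\nu$.

In time almost linear in $\nu\lambda$, the first outcome can be replaced by $\mathrm{cap}(S)\le\lambda$ and $\mathrm{vol}(S)=O(\nu\lambda)$. This exact version also holds for vertex cuts.

For the last result, fix a rational $q>1$. On an undirected graph, consider
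$$F(x)=\frac1q\sum_{e=\{v,w\}}\omega_e|x_v-x_w|^q+\frac1q\sum_va_vx_v^q-\sum_vb_vx_v,\qquad x\ge0 .$$
The data are rationals with $O(\log U)$ bits, satisfying $\omega_e\in[1/U,U]$, $a_v\in\{0\}\cup[1/U,U]$ and $\sum_v b_v^+\le U$. Put $\bar d_v=\deg(v)+2$.

**Corollary 5 (diffusions).** Let $x^\circ$ be a minimizer of $F$ with $\|x^\circ\|_\infty\le U$. In time almost linear in $\sum_{v\in\mathrm{supp}\,x^\circ}\bar d_v$, one can compute $x$ with
$$0\le x\le x^\circ,\qquad F(x)-F(x^\circ)\le\frac5U\sum_v\bar d_vx^\circ_v .$$

Increasing $U$ increases the accuracy. Two cases are of particular interest.

- The dual of ℓ_p-norm flow diffusion [FWY20] has $q=p/(p-1)$ and $a=0$.
- After a diagonal rescaling, ℓ₁-regularized PageRank [FRS+19] has $q=2$, edge weights multiplied by $(1-\alpha)/2$, $a_v=\alpha D_v$ and $b_v=\alpha(s_v-\rho D_v)$. Here $D_v$ is the weighted degree, $s$ the seed distribution, $\alpha$ the teleportation parameter and $\rho$ the regularization parameter.

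### 1.3 The best previous results

**Flows.** Minimum-cost flow takes time $m^{1+o(1)}$ on a graph with $m$ arcs [CKL+22, BCK+23], but these algorithms read the whole graph. Local blocking-flow and push-relabel methods take time $\tilde O(kh)$, where $h$ controls the quality of an approximate answer [OZ14, HRW17, CMT26]. The exact local algorithm of Orecchia and Zhu [OZ14] takes time $\tilde O(k^{3/2})$. I know of no earlier almost-linear exact local algorithm, even for maximum flow.

**Cuts.** For unit capacities, Forster et al. [FNS+20] give randomized algorithms with time $O(\nu\lambda^2)$ for the exact problem and $O(\nu\lambda/\epsilon)$ for the approximate one. The known deterministic bounds are $\lambda^{O(\lambda)}\nu$ [CHI+17] and $\tilde O(\nu^{3/2}\lambda)$ [NSY19]. Up to subpolynomial factors, Corollary 4 saves a factor $\lambda$ over [FNS+20]. It is also deterministic and allows capacities.

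**Flow diffusion.** The local algorithm of [FWY20] has a polynomial running time, at least cubic in the cluster volume for $p=2$. Chen, Peng and Wang [CPW21] solve $p=2$ in time nearly linear in the whole graph. They ask for a strongly local algorithm with nearly linear dependence on the output size, and for efficient algorithms for other $p$. Corollary 5 answers both questions, with subpolynomial rather than polylogarithmic overhead.

**PageRank.** The $O(1/(\alpha\rho))$ bound of [ACL06] was recently improved to $\tilde O(\min\{\rho^{-2},1/(\rho\sqrt\alpha)\})$ [WY26, CWY26, Zho26]. Li, Xu, Yang and Zhou [LXYZ26] then obtained degree-normalized error $\rho$ in expected time $\rho^{-1-o(1)}$, on unweighted graphs and with idealized exact linear solves.

The support of $x^\circ$ has volume $O(1/\rho)$ in an unweighted graph, and it can be far smaller. The bounds I know in terms of the support, such as [MWP23, WY26], lose at least a factor of the support size or a power of $1/\alpha$. Corollary 5 is almost linear in the support volume itself, is deterministic, and allows weights.

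When $\lambda$ or $1/\alpha$ is smaller than our subpolynomial overhead, the earlier bounds can still be better.

### 1.4 The idea

Garber, Livney and Sabach [GLS22] replace an exact proximal step by a *weak proximal oracle*, a notion going back to [AHHL17, GK19]. The oracle need not minimize the regularized objective. It only has to compete with the optimal solution, up to a multiple of the regularizer. Its cost can then depend on the size of the optimum (for them, its rank), while repeated calls still contract a gap geometrically.

Our method resembles theirs, with volume in place of rank and a barrier as the regularizer. An exact barrier step would involve the whole graph. Our oracle reads $O(k)$ new arcs and competes with a truncation of the optimal flow.

Local algorithms usually charge an explored vertex to the mass it retains [ACL06, OZ14, WY26]. Barrier steps break this argument, because a sink can fill, be explored, and drain again. Our first new ingredient is a temporary *anchor* at each explored sink. Anchors are weak enough to let the gap halve, yet too many of them would exceed the available potential. The second is a scaling argument that creates the sinks Theorem 2 needs and keeps every subproblem $O(\nu)$-local.

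Shifted power barriers, which let arcs be inserted with zero flow, come from [CKL+22, BLS23]. Dyadic approximation of convex functions is used similarly in [CPW21].

## 2. Tools

We use two published results.

**Theorem A [BCK+23].** A linear minimum-cost flow problem with $m$ arcs and integer data bounded by $U$ can be solved deterministically, with an integral optimal flow, in time $m^{1+o(1)}\mathrm{polylog}\,U$.

This also solves feasible systems of integer difference constraints. These are shortest-path problems: send one unit from the root to every vertex, and read off distances along the arcs that carry flow.

Below, a circulation is a signed vector on the arcs with zero net outflow everywhere, and $\|D\|_\ell=\sum_e\ell_e|D_e|$.

**Theorem B** (the solver of [CKL+24, Definition 3.7 and its accompanying theorem], restated in [Liu25, §2]; we specialize its parameters). There are $\kappa=m^{-o(1)}\in(0,1/2]$ and a deterministic data structure as follows. It is initialized with $\varepsilon>0$ and a graph carrying flow values $f_e$, lengths $\tilde\ell_e>0$ and gradients $\tilde g_e$. The graph always has at most $m$ arcs and $O(m)$ vertices. All input magnitudes and inverse lengths are at most $2^{\mathrm{polylog}\,m}$. The operations are:

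- *Insert* an arc with flow zero.
- *Step.* This either certifies that $\tilde g\cdot D\ge-\frac12\|D\|_{\tilde\ell}$ for every circulation $D$, or implicitly adds to $f$ a circulation $D$ with
$$\tilde g\cdot D=-\kappa\varepsilon,\qquad\|D\|_{\tilde\ell}\le\varepsilon .$$
In the second case it reports some arcs with their current flows. Afterwards every arc satisfies $\tilde\ell_e|f_e-\bar f_e|\le\varepsilon$, where $\bar f_e$ is its last reported (or initial) value.
- *Update* the length and gradient of an arc just reported.

Initialization, $t$ steps, and all reports, updates and insertions take total time $(m+t)m^{o(1)}$.

Call a feasible flow *proper* if its net outflow is $b_v$ whenever $b_v\ge0$, and is nonpositive at every sink. Given any feasible flow, delete cycles and surplus paths from a path decomposition. The result is proper and is a sum of source-to-sink paths of total value $\Delta$. It costs no more, because costs are nondecreasing.

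## 3. The oracle

In this section the instance is $k$-local, the costs are linear, $c(f)=\sum c_ef_e$, and some feasible flow uses only explicit arcs. Let OPT be the optimal cost.

Whenever we meet a vertex with $t_v\ge\Delta$, we ignore its hidden out-arcs and set $h_v=0$ and $t_v=\Delta$. This preserves OPT, since every path can stop at the first such vertex. Now all vertices satisfy $h_v\le k$ and
$$\sigma_v:=h_v\Delta/k\le t_v\le U .$$

### 3.1 The known network

The *known network* $N$ contains the explicit arcs and the hidden out-arcs of the vertices *opened* so far. The endpoints of these arcs are *seen*. A seen vertex is *closed* if $h_v\ge1$ and it has not been opened.

The network also contains a root. Each seen vertex has two zero-cost arcs to the root: a *sensor* of capacity $\sigma_v$ and a *drain* of capacity $t_v-\sigma_v$. Arcs of capacity zero are omitted. We write $y_v$ for the flow on the sensor of $v$.

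An *$N$-flow* obeys the capacities and has net outflow $b_v^+$ at each vertex other than the root. Such flows give exactly the proper flows on the known arcs. Their minimum cost $\mathrm{OPT}(N)$ is an integer and is at least OPT. Theorem A finds an optimal $N$-flow after each sensor is merged with its drain.

**Lemma 6 (oracle).** Suppose $N$ has $m_0$ arcs and $\mathrm{OPT}(N)\le\mathrm{OPT}+\Gamma$, for a given $\Gamma$ with $1\le\Gamma\le(kU)^{O(1)}$. In time almost linear in $m_0+k$, one can add $O(k)$ arcs to $N$ by opening vertices, so that afterwards $\mathrm{OPT}(N)\le\mathrm{OPT}+\Gamma/2$.

### 3.2 The algorithm

We make no attempt to optimize constants. Set
$$\beta=\tfrac1{40},\qquad K=4\cdot6^{40}k,\qquad W=14+\frac{4m_0}K,\qquad M=WK,\qquad\mu=\frac\Gamma M,$$
$$m=m_0+6K+\lceil2^{\sqrt{\log U}}\rceil,\qquad\delta=\frac1{8m^2U},\qquad\gamma=\frac\beta{\log_2(2U/\delta)},\qquad\varepsilon=\frac{\gamma\kappa}{12}.$$
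Let $\varphi(s)=(2U/s)^\gamma$. Then $\varphi(s)\ge1$ for $0<s\le2U$, and $\varphi(s)\le2$ for $s\ge\delta$.

The regularizer $B(f)$ is the sum of the following terms.

- **Box terms.** Each arc of $N$ has the terms $\varphi(f_e+\delta)$ and $\varphi(u_e+\delta-f_e)$. The sensor of a closed vertex has only the first.
- **Anchors.** Each vertex opened during this call of the oracle has the term
$$Wh_v\left(\frac{\sigma_v}{2y_v}\right)^\beta .$$

Put $\Psi(f)=c(f)/\mu+B(f)$ and $g=\nabla\Psi$.

Every term $T$ is a constant multiple of $s_T^{-p_T}$, where $p_T\in\{\gamma,\beta\}$ and the *slack* $s_T$ equals $\pm f_e$ plus a constant, for one arc $e$. Define
$$w_T=p_TT,\qquad\ell_e=\sum_{T\text{ on }e}\frac{w_T}{s_T}.$$
Thus $dT/ds_T=-w_T/s_T$. The data structure always stores $\tilde g_e$ and $\tilde\ell_e$ equal to $g_e$ and $\ell_e$ evaluated at $\bar f_e$.

To *open* $v$, add its hidden out-arcs and the sensors and drains of newly seen vertices, all with zero flow. Add their box terms, the missing box term of the sensor of $v$, and the anchor of $v$.

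The oracle runs as follows.

1. Start from an optimal $N$-flow $f^0$, with no anchors. Open every closed vertex with $y_v\ge\sigma_v/2$. Initialize the data structure, reserving isolated vertices for those not yet seen.
2. Call *Step*. If it returns a certificate, stop.
3. Otherwise, open every closed vertex whose sensor was just reported with $y_v\ge\sigma_v/2$. Update the reported arcs, insert the new arcs, and return to 2.

### 3.3 Proof of Lemma 6

Call $f$ *relaxed* if it has the net outflows of an $N$-flow and $-\delta\le f_e\le u_e+\delta$ on every arc. Parts (a) and (b) apply as long as $N$ has at most $m$ arcs. Part (c) shows that this limit is never exceeded.

**(a) Every relaxed flow satisfies**
$$c(f)\ge\mathrm{OPT}(N)-\tfrac14.\tag{1}$$

Let $f^N$ be an optimal $N$-flow. Shortest-path potentials in its residual graph give reduced costs $c'_e$ with $|c'_e|\le2mU$. They satisfy $f^N_e=0$ if $c'_e>0$, and $f^N_e=u_e$ if $c'_e<0$. Since $f-f^N$ is a circulation,
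$$c(f)-c(f^N)=\sum_ec'_e(f_e-f^N_e)\ge-2m^2U\delta=-\tfrac14 .$$

**(b) The flow stays relaxed, and each successful step lowers $\Psi$ by at least $\kappa\varepsilon/2$.**

We prove by induction that all slacks are positive and that $y_v\le\sigma_v$ for closed $v$. These statements hold initially and imply that $f$ is relaxed.

Every sensor has $\sigma_v\ge1/k\ge\delta$. At a relaxed flow, box slacks are therefore at most $2U$, and $y_v\le2\sigma_v$. So every term is at least 1, and $w_T\ge\gamma$.

Let $f'$ lie on the segment traversed by a step. Then $\tilde\ell_e|f'_e-\bar f_e|\le2\varepsilon$. Also $\tilde\ell_e\ge\gamma/\bar s_T$ for every term on $e$, where $\bar s_T$ is the slack at $\bar f_e$. Hence
$$|s_T(f')/\bar s_T-1|\le2\varepsilon/\gamma=\kappa/6\le1/12 .$$
So slacks stay positive.

Before the step, a closed vertex has $\bar y_v<\sigma_v/2$. After the step it has
$$y_v\le\sigma_v/2+(\sigma_v/2+\delta)/12<\sigma_v .$$
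This completes the induction. It also shows that the box term added to a sensor on opening has slack at least $\delta$.

The quantity $w_T/s_T$ is proportional to $s_T^{-1-p_T}$, so its relative change is at most $3\cdot\kappa/6$. Therefore
$$|g_e(f')-\tilde g_e|\le\tfrac\kappa2\tilde\ell_e,\qquad|\ell_e(f')-\tilde\ell_e|\le\tfrac\kappa2\tilde\ell_e.\tag{2}$$
The same bounds hold at the current flow between steps. Integrating along the step, $\Psi$ changes by at most
$$\tilde g\cdot D+\tfrac\kappa2\|D\|_{\tilde\ell}\le-\kappa\varepsilon/2 .$$

**(c) Few arcs are added and few steps are taken.**

Let $H=\sum h_v$, summed over the vertices opened in this call. Let $Z\ge0$ be the total decrease of $\Psi$ caused by steps.

Initially $B\le4m_0\le M$. Opening $v$ adds at most $3h_v$ arcs and at most $7h_v$ box terms, each of value at most 2. Its anchor is at most $Wh_v$, because $y_v\ge\sigma_v/2$ at that moment. So the opening raises $\Psi$ by at most $2Wh_v$.

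By (1), $c(f^0)-c(f)\le\Gamma+\frac14\le2\mu M$. Combining these bounds gives
$$B(f)+Z\le3M+2WH.\tag{3}$$

The flows on the arcs into the root sum to $\Delta$, and each is at least $-\delta$. The anchored sensors therefore carry at most $\Delta+m\delta\le2\Delta$ in total. Apply Jensen's inequality to $s\mapsto s^{-\beta}$, with weights $h_v/H$:
$$B(f)\ge W\sum_{v\text{ anchored}}h_v\left(\frac{\Delta}{2k\,(y_v/h_v)}\right)^\beta\ge WH\left(\frac H{4k}\right)^\beta.\tag{4}$$

Consider the openings one at a time, and suppose one of them first makes $H\ge K$. Then $H\le K+k\le2K$, so $N$ still has at most $m$ arcs, and (3) and (4) apply. They give $6WH\le B(f)\le5WH$, a contradiction.

Thus $H<K$ throughout, at most $3K=O(k)$ arcs are added, and
$$B(f)+Z\le5M.\tag{5}$$

Since $M=O(m)$ and $1/\gamma=\mathrm{polylog}\,m$, the number of successful steps is at most $10M/(\kappa\varepsilon)=m^{1+o(1)}$. Every term is at most $5M$, so every slack is at least $2^{-\mathrm{polylog}\,m}$. The magnitude conditions of Theorem B hold, and the running time is $m^{1+o(1)}$.

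**(d) The final flow competes with the optimum.**

Write an optimal flow of the whole instance as a sum of source-to-sink paths. We turn it into a vector $z$ on the final network $N$.

- A path using only known arcs is continued to the root through the sensor and drain of its sink. These continuations can be chosen within the capacities.
- Any other path is cut just before its first unknown arc. It then ends at a closed vertex, and we continue it through that vertex's sensor.

Costs are nonnegative, so $c(z)\le\mathrm{OPT}$. The vector $D=z-f$ is a circulation. We have $z\ge0$, and $z$ exceeds capacity only on closed sensors, which have no upper box term. Hence all slacks at $z$ are nonnegative, and
$$r_T:=\frac{s_T(z)-s_T(f)}{s_T(f)}\ge-1 .$$

The final certificate and (2) give $g\cdot D\ge-\frac34\|D\|_{\tilde\ell}\ge-\|D\|_\ell$. Therefore
$$0\le g\cdot D+\|D\|_\ell=\frac{c(z)-c(f)}\mu+\sum_Tw_T(|r_T|-r_T).$$
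Since $|r_T|-r_T\le2$ and $\sum_T w_T\le\beta B(f)$, we obtain the inequality
$$c(f)\le\mathrm{OPT}+2\beta\mu B(f).$$
By (5), the last term is at most $10\beta\Gamma=\Gamma/4$. By (1),
$$\mathrm{OPT}(N)\le\mathrm{OPT}+\Gamma/4+1/4\le\mathrm{OPT}+\Gamma/2.\qquad\blacksquare$$

**Proposition 7.** Under the assumptions of this section, an integral proper optimal flow can be computed in time almost linear in $k$, reading $O(k\log(kU))$ arcs.

*Proof.* Start with no open vertices and with $\Gamma$ the least power of two that is at least $kU^2$. Apply Lemma 6 and halve $\Gamma$, until $\Gamma=1/2$. The network always has $O(k\log(kU))$ arcs. At the end $\mathrm{OPT}(N)=\mathrm{OPT}$, since both are integers. Apply Theorem A once more. ∎

## 4. Proof of Theorem 2

Call a sink *full* if its excess is zero. A proper flow delivers exactly $\Delta$ to the sinks, so
$$\sum_{v\text{ full}}h_v\le k.\tag{6}$$

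**A starting flow.** Add a new sink of capacity $\Delta$. Join each source $v$ to it by an explicit arc of capacity $b_v$ and slope $2kU+1$. The new instance is $2k$-local and has a feasible flow on explicit arcs.

We claim that no proper optimal flow $f$ uses the new arcs. Otherwise, deleting them leaves positive excess at some source. Comparing with a feasible flow of the original instance gives a residual path from that source to a vertex of negative excess. Take the path simple, and stop it at the first such vertex.

Each forward arc on the path is explicit or leaves a full sink. By (6), the path costs at most $2kU$ per unit. Moving a little flow from the new arc to this path lowers the cost, a contradiction.

**Convex costs.** Enlarge $U$ to a power of two that also bounds the new slopes. Let $f$ be the current integral proper flow. For each arc, take as breakpoints those of
$$0,\quad u_e,\quad f_e,\quad f_e\pm2^j\ \ (j\ge0)$$
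that lie in $[0,u_e]$. Subdivide the two end intervals so that all gaps are powers of two. Let $\hat c_e$ interpolate $c_e$ linearly between these points.

Then $\hat c_e$ is convex and $\hat c_e\ge c_e$. It has at most $r=O(\log U)$ pieces, whose slopes are nonnegative multiples of $1/U$.

Replace each arc, when it is queried, by one parallel arc per piece, and multiply the costs by $U$. With $h_v$ replaced by $rh_v$, this is a $2rk$-local linear instance. Proposition 7 gives an integral proper flow $f'$ minimizing $\hat c$.

Let $f^*$ be an integral optimal flow. If $f^*_e\ne f_e$, some breakpoint lies between $(f_e+f^*_e)/2$ and $f^*_e$, inclusive. The functions $\hat c_e$ and $c_e$ agree at that point and at $f_e$. By convexity,
$$\hat c_e\!\left(\frac{f_e+f^*_e}2\right)\le\frac{c_e(f_e)+c_e(f^*_e)}2 .$$
This also holds when $f_e^*=f_e$. Summing gives $c(f')-\mathrm{OPT}\le\frac12(c(f)-\mathrm{OPT})$. After $O(\log(kU))$ repetitions the gap is less than 1, and hence zero.

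**The potential.** Let $E'$ consist of the original explicit arcs, the arcs carrying flow, and the hidden arcs leaving full sinks. By (6), $|E'|\le k\,\mathrm{polylog}(kU)$.

On the endpoints of $E'$, solve the difference constraints given by $x\ge0$, (C1), and (C2) for the arcs of $E'$. The system is feasible because the flow is optimal. Extend an integral solution by zero.

An arc outside $E'$ carries no flow and leaves a sink that is not full. Its tail has potential zero, so it also satisfies (C2). ∎

## 5. Proof of Theorem 1

Let $S^*=\mathrm{supp}\,x^*$, and let $f^*$ be an optimal flow. Slopes are now positive, so (C2) implies that every arc carrying flow has its tail in the support of the potential. In particular, all sources lie in $S^*$.

We also have $\|x^*\|_\infty\le\nu U$. Otherwise two consecutive values in $\{0\}\cup\{x^*_v\}$ would differ by more than $U$. Lowering all values above that gap by 1 would preserve (C1) and (C2), contradicting minimality.

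For $\rho>0$, let $I_\rho$ be the instance with balances $b_v-\rho d_v$. Throughout this section, $\mathrm{ex}$ refers to the *original* balances. Thus $f$ is feasible for $I_\rho$ when $\mathrm{ex}_f(v)\le\rho d_v$ for all $v$. Define the *overflow*
$$\mathrm{ov}(f)=\sum_v\mathrm{ex}_f(v)^+ .$$

**Lemma 8.**

1. Every optimal potential $x$ of $I_\rho$ satisfies $x\le x^*$.
2. If $f$ has least overflow among the optimal flows of $I_\rho$, then $\mathrm{ex}_f\le0$ outside $S^*$. In particular, $\mathrm{ov}(f)\le\rho\nu$.

*Proof.* (1) Let $f$ be optimal for $I_\rho$, and suppose $A=\{v:x_v>x^*_v\}$ is nonempty. On an arc leaving $A$, the potential difference is strictly larger under $x$ than under $x^*$. So (C2) gives $f_e\ge f^*_e$. Likewise $f_e\le f^*_e$ on arcs entering $A$. Thus
$$\sum_{v\in A}\mathrm{ex}_f(v)\le\sum_{v\in A}\mathrm{ex}_{f^*}(v)\le0 .$$
But (C1) for $I_\rho$ gives $\mathrm{ex}_f(v)=\rho d_v>0$ on $A$, a contradiction.

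(2) Suppose $\mathrm{ex}_f(v)>0$ and $x^*_v=0$. A path decomposition of $f^*-f$ contains a path from $v$ to a vertex $w$ with $\mathrm{ex}_f(w)<\mathrm{ex}_{f^*}(w)\le0$. Push a small amount along it. This moves each affected $f_e$ toward $f^*_e$.

By convexity and (C2) for $(f^*,x^*)$, a step of the path from $i$ to $j$ costs at most $x^*_i-x^*_j$ per unit. This holds whether the arc is traversed forward or backward. The whole path therefore costs at most $x^*_v-x^*_w\le0$.

The new flow is feasible for $I_\rho$, costs no more, and has smaller overflow, a contradiction. ∎

We let $\rho$ run down through powers of two. We maintain an integral optimal potential $x$ of $I_\rho$ and an optimal flow $f$ of least overflow. The flow values are multiples of $\min(\rho,1)$. We start at the least power of two $\rho\ge U$, with $f=0$ and $x=0$.

**Passing from $2\rho$ to $\rho$.** Let $(f,x)$ be the pair for $I_{2\rho}$, and let $S=\{v:\mathrm{ex}_f(v)>0\}$. By (C1) and Lemma 8,
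$$\mathrm{supp}\,x\subseteq S\subseteq S^* .$$

Form a residual instance with balances $b'_v=\mathrm{ex}_f(v)-\rho d_v$. For $e=(v,w)$, put
$$R_e(z)=c_e(f_e+z)-c_e(f_e)-(x_v-x_w)z,\qquad-f_e\le z\le u_e-f_e .$$
By (C2), this convex function is minimized at zero. Replace $e$ by a forward arc with capacity $u_e-f_e$ and cost $R_e(z)$, and a backward arc with capacity $f_e$ and cost $R_e(-z)$. Omit arcs of capacity zero. All slopes are nonnegative integers. The instance is feasible, as $f^*-f$ shows.

Make explicit all arcs that arise from original arcs with tail in $S$. Every other original arc carries no flow and gives only a forward arc, which we leave hidden.

All residual sources lie in $S$, and their total supply is at most $\rho\,\mathrm{vol}(S)$. Every $v\notin S$ has sink capacity at least $\rho d_v$. So the residual instance is $k$-local with
$$k=2\,\mathrm{vol}(S)\le2\nu .$$

Measure flow in units of $\min(\rho,1)$, keeping the slopes fixed, and apply Theorem 2. Let $z_e^+$ and $z_e^-$ be the resulting forward and backward flows, and let $x'$ be the potential. If there is no residual supply, take all of these to be zero.

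We claim that $x+x'$ certifies $f+z^+-z^-$ in $I_\rho$. Feasibility is immediate. Condition (C1) holds on $\mathrm{supp}\,x'$ by residual optimality. It holds on $\mathrm{supp}\,x$ because those vertices have $b'_v=\rho d_v>0$, and Theorem 2 leaves zero excess at sources.

For (C2), let $Q(z)=R_e(z)-(x'_v-x'_w)z$. Then $z^+_e$ minimizes $Q$ over $z\ge0$, and $-z_e^-$ minimizes it over $z\le0$. Both minima are at most $Q(0)=0$. By convexity,
$$Q(z_e^+-z_e^-)+Q(0)\le Q(z_e^+)+Q(-z_e^-)\le\min Q .$$
This proves the claim.

Replace $x$ by $x+x'$. By Lemma 8, $x\le x^*$. The optimal flows of $I_\rho$ are exactly the feasible flows certified by $x$. They use only arcs with tail in $\mathrm{supp}\,x$. On each such arc, (C2) confines the flow to an interval with integer endpoints, which binary search finds.

Minimizing overflow among these flows is therefore a linear minimum-cost flow problem with $O(\nu)$ arcs. (Sink capacities can be truncated at $\nu U$.) Solving it by Theorem A restores the invariant.

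**Termination.** Stop when $\mathrm{ov}(f)<1$. By Lemma 8, this happens by the time $\rho<1/\nu$. So there are $O(\log(\nu U))$ rounds, and all arc capacities, supplies and slopes in them are at most $(\nu U)^{O(1)}$.

Finally, minimize overflow among the flows that satisfy (C2) for $x$ and have nonnegative excess on $\mathrm{supp}\,x$. This is a minimum-cost flow problem with $O(\nu)$ arcs and integer data. The current $f$ shows that its value is below 1, so its value is zero.

An integral solution is feasible for the original instance and is certified by $x$. Thus $x$ is an optimal potential. Since $x\le x^*$, we have $x=x^*$. ∎

## 6. Proofs of the corollaries

**Corollary 3.** Give every arc cost zero. Add a new sink of capacity $\Delta+1$. Join each source to it by an explicit *discard* arc of capacity $\Delta+1$ and slope 1. Theorem 2 gives a proper flow that discards as little as possible, and an optimal potential $x$.

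Let $S=\mathrm{supp}\,x$. The new sink is not full, so it lies outside $S$. By (C2), original arcs leaving $S$ are saturated, arcs entering $S$ are empty, and every source that discards flow lies in $S$. By (C1), the amount discarded is $b(S)-\mathrm{cap}(S)$.

Every feasible flow discards at least $b(S')-\mathrm{cap}(S')$, for every set $S'$ of original vertices. So $S$ is a maximizer. ∎

**Corollary 4.** If $d_s>\nu$, no $L$ exists. Otherwise let $\theta=\epsilon\lambda/\nu$, and set
$$b_s=3\lambda-\theta d_s,\qquad b_v=-\theta d_v\quad(v\ne s).$$
Make the arcs out of $s$ explicit. The instance is $(3\nu/\epsilon)$-local, and it becomes integral after scaling by $\nu/\epsilon$. Corollary 3 finds a set $S$ maximizing
$$3\lambda\,[s\in S]-\theta\,\mathrm{vol}(S)-\mathrm{cap}(S).$$
If $L$ exists, the maximum is at least $(2-\epsilon)\lambda$. Whenever the maximum is that large, $s\in S$ and
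$$\mathrm{cap}(S)+\theta\,\mathrm{vol}(S)\le(1+\epsilon)\lambda,$$
which gives both bounds. For the exact version, take $\epsilon=1/(\lambda+1)$ and use integrality.

For vertex cuts, the size of the cut is the number of out-neighbors outside the set. Use the standard splitting. Replace $v$ by an arc $v_{\rm in}\to v_{\rm out}$ of capacity 1, give the arcs $v_{\rm out}\to w_{\rm in}$ capacity $\lambda+1$, and use the seed $s_{\rm out}$.

A set $L$ of volume at most $\nu$ with at most $\lambda$ out-neighbors yields a cut of volume at most $3\nu$ and capacity at most $\lambda$. Conversely, if $\mathrm{cap}(S)\le\lambda$, then $\{v:v_{\rm out}\in S\}$ has at most $\lambda$ out-neighbors and volume at most $\mathrm{vol}(S)$. ∎

**Corollary 5.** Replace each edge by two opposite arcs of the same weight. Add a ground vertex, with $x^\circ=0$ there. Whenever $a_v>0$, add an arc of weight $a_v$ from $v$ to the ground. For an arc $e=(v,w)$, define
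$$J_e(x)=\omega_e\big((x_v-x_w)^+\big)^{q-1}.$$
For an original vertex $v$, define
$$r_v(x)=b_v+\sum_{e\text{ into }v}J_e(x)-\sum_{e\text{ out of }v}J_e(x).$$
Then $r=-\nabla F$. Optimality gives $r(x^\circ)\le0$, with equality on $\mathrm{supp}\,x^\circ$. In particular, every vertex with $b_v>0$ lies in this support. Summing over the support shows that $J(x^\circ)$ sends at most $U$ to the ground.

*Discretization.* Put $\eta=1/U$, $u=\lceil U^q/\eta\rceil+1$ and $P_e(z)=(z/\omega_e)^{1/(q-1)}$. Choose $\theta=U^{-O(1)}$ so that
$$\theta\le P_e((j+1)\eta)-P_e(j\eta)$$
for all $0\le j\le u$ and all admissible weights. Build an instance as follows.

- Every arc has capacity $u$.
- The $j$-th unit on $e$ has slope $\lceil P_e(j\eta)/\theta\rceil\ge1$.
- Vertex $v$ has balance $\tilde b_v=\lfloor b_v/\eta\rfloor-2\bar d_v$.
- The ground is a sink of capacity $U^2+1$.

The flow $J(x^\circ)/\eta$ is feasible. Theorem 1 gives an integral optimal flow $f$ and the potential $x^*$. A proper flow cannot fill the ground, so the ground has potential zero. Put $x=\theta x^*$. By (C2),
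$$J_e(x)\ge\eta f_e,\qquad\text{and}\qquad J_e(x)\le\eta(f_e+2)\ \text{ if }f_e<u.\tag{7}$$

*Support.* Suppose $A=\{v:x_v>x^\circ_v\}$ is nonempty. On arcs entering $A$, (7) gives $\eta f_e\le J_e(x)\le J_e(x^\circ)$.

On arcs leaving $A$, we have $\eta f_e\ge J_e(x^\circ)-2\eta$. This follows from (7) if $f_e<u$, and from $\eta u>U^q\ge J_e(x^\circ)$ otherwise. Using (C1),
$$0=\eta\sum_{v\in A}\mathrm{ex}_f(v)\le\sum_{v\in A}\big(\eta\tilde b_v-b_v+r_v(x^\circ)+2\eta(\bar d_v-1)\big)\le-2\eta|A|,$$
a contradiction. So $x\le x^\circ$, which also gives the running time.

*Accuracy.* Now $J_e(x)\le U^q<\eta u$, so no arc is saturated. By (7) and $\mathrm{ex}_f\le0$,
$$r_v(x)\le b_v-\eta\tilde b_v+2\eta\bar d_v\le5\eta\bar d_v .$$
By convexity,
$$F(x)-F(x^\circ)\le r(x)\cdot(x^\circ-x)\le5\eta\sum_v\bar d_vx^\circ_v.\qquad\blacksquare$$
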